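\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks, allcolors=blue]{hyperref}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\F}{{\mathcal{F}}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{question}[definition]{Question}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\title{A ratio limit theorem for prime links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $P_n$ be the number of prime links in $S^3$ with crossing number $n$. We show that almost every prime link contains many sublinks which can be exchanged for others at the price of one crossing. Using these, we prove that $P_{n+1}/P_n$ converges, with a polynomial error term. In particular, $P_{n+1}>6P_n$ for all large $n$, so the number of prime links is eventually increasing. We also find that almost all prime links with $n$ crossings are chiral and non-hyperbolic.
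\end{abstract}
\maketitle

\section{Introduction}
The \emph{crossing number} of a link $L\subset S^3$ is the least number of crossings in a diagram for $L$. Since the time of Tait, prime knots and links have been tabulated in order of crossing number, and the tables grow quickly. However, it is hard to compare one crossing number with the next. Adding a crossing to a minimal diagram might lower the crossing number, and different links might give the same result. Adams \cite[Section 2.1]{A} lists as unsolved the problem of showing that there are more prime knots with $n+1$ crossings than with $n$. Here we consider the corresponding problem for the number $P_n$ of prime links with crossing number $n$.
\begin{question}\label{q:main}
Is $P_{n+1}>P_n$ for all large $n$? Does $P_{n+1}/P_n$ converge?
\end{question}
Our strategy comes from Kesten's ratio limit theorem for self-avoiding walks \cite{K}; see also \cite{Mad}. One finds two local patterns whose sizes differ by a fixed amount, shows that both occur often, and exchanges one for the other. For links there is a further difficulty, since a pattern can be present in a link without being visible in a minimal diagram. We construct patterns which are almost always visible, and almost never moved by a symmetry. This gives our main result.
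\begin{theorem}\label{thm:main}
There are constants $\mu$ and $c>0$, with $6.14<\mu<10.4$, such that
\[
P_{n+1}/P_n=\mu+O(n^{-c}).
\]
This holds with the same $\mu$ whether or not links are identified with their mirror images, and whether or not knots are counted as links.
\end{theorem}
The first of the following corollaries completes the answer to Question \ref{q:main}. The second comes out of the proof.
\begin{corollary}\label{cor:mono}
For all sufficiently large $n$ we have $P_{n+1}>6P_n$.
\end{corollary}
\begin{corollary}\label{cor:generic}
Among prime links with crossing number $n$, the proportion which are amphichiral is $O(n^{-c})$, and the proportion which are knots or are hyperbolic is $O(e^{-n^{0.9}})$.
\end{corollary}
For alternating links, the flyping theorem \cite{MT} turns such questions into questions about planar maps. In this way Sundberg and Thistlethwaite \cite{ST} showed that prime alternating links have exponential growth rate $6.1479\ldots$, and Kunz-Jacques and Schaeffer \cite{KS} found their asymptotic number. For all prime links, Welsh \cite{W} proved $\limsup P_n^{1/n}\le 13.5$ and Stoimenow \cite{S} lowered the bound to less than $10.4$. The bounds on $\mu$ in Theorem \ref{thm:main} come from these papers. The work closest to ours is that of Malyutin \cite{Mal}, who used local modifications of minimal diagrams to show that the proportion of hyperbolic links does not tend to $1$. To our knowledge, no earlier result compares $P_{n+1}$ with $P_n$ for all large $n$.

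We do not settle Adams's problem for knots, because our control over visibility comes from deleting components. We also give no explicit threshold in Corollary \ref{cor:mono}.

Unless we say otherwise, links are unoriented and may have one component, and homeomorphisms of $S^3$ preserve orientation. A sphere is \emph{small} if it meets the link transversely in at most two points, and a ball is \emph{trivial} if it meets the link in the empty set or in an unknotted arc. A link other than the unknot is \emph{prime} if each small sphere bounds a trivial ball. We write $\A_n$ for the set of prime links with crossing number at most $n$, and $N_n=|\A_n|$. A link in $\A_n$ has at most $n$ components. We fix one minimal diagram for each prime link.

\subsection{Organization}
Section \ref{sec:walls} shows how to record a tangle by adding two components to a link. Section \ref{sec:count} uses this to estimate $N_n$, and finds many different tangles in a typical link. Section \ref{sec:clusters} defines the patterns, Section \ref{sec:main} proves the results above, and Section \ref{sec:examples} contains two examples.

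\section{Walls and Cages}\label{sec:walls}
In this section $D\subset S^2$ is a diagram for a link $L$, which lies close to $S^2\times\{0\}$ in $S^2\times[-1,1]\subset S^3$.

\begin{definition}
A \emph{wall} of \emph{width} $b>0$ is the boundary $W$ of a disk $\Delta\subset S^2$, meeting $D$ transversely in $b$ non-crossing points which are numbered counterclockwise. Its \emph{ball} is $B=\Delta\times[-1,1]$. We identify $\partial B$ with a standard $b$-punctured sphere whose equator is $W$. Two walls, possibly in different diagrams, are \emph{equivalent} if there is a homeomorphism $(S^3,L,B)\to(S^3,L',B')$ respecting these identifications.
\end{definition}

\begin{definition}
A \emph{system} is a set of disjoint walls whose disks are pairwise disjoint or nested. We adjust the heights of the balls so that their boundaries are disjoint. A submanifold $Y\subset S^3$ is \emph{clean} if each small sphere in $Y$ bounds a trivial ball in $Y$. A system is \emph{clean} if its walls have width at least $4$ and their spheres cut $S^3$ into clean pieces.
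\end{definition}

\begin{definition}
A crossing is \emph{idle} if the vertical arc between its two strands is homotopic, in the exterior of $L$ and relative to its endpoints, into the boundary of the exterior. A wall is \emph{active} if there is a non-idle crossing on each side of it.
\end{definition}

Orient $L$, and recall that its fundamental quandle consists of homotopy classes of paths from a basepoint to the boundary of the exterior. It has a Wirtinger presentation with a generator for each edge of $D$. It determines a non-split link up to a homeomorphism which may reverse orientation \cite{J,Mat,FR}. At an idle crossing, the four generators are equal in the quandle.

\begin{lemma}\label{lem:active}
If $L$ is prime, then $D$ has at least two non-idle crossings, and every system of active walls is clean.
\end{lemma}
\begin{proof}
Crossings between different components are non-idle, which proves the first claim unless $L$ is a knot. For a knot with at most one non-idle crossing, all of the generators are equal, so $L$ would be the unknot.

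Next, observe that a crossing whose vertical arc lies in a trivial ball is idle. Hence no trivial ball contains a whole side of the sphere of an active wall, and in particular the width is not $2$. A small sphere in a piece $Y$ bounds a trivial ball in $S^3$. If this ball were not in $Y$, it would contain a whole side of a sphere in $\partial Y$.
\end{proof}

We will mark walls using copies of the following tangle.

\begin{lemma}\label{lem:M}
There is a two-string tangle $M=(B^3,\alpha\cup\gamma)$ with these properties.
\begin{enumerate}
\item $M$ is clean, its four-punctured boundary is incompressible, and with cone angle $\pi$ it is a hyperbolic orbifold of finite volume.
\item The arc $\alpha$ is unknotted, and $\gamma$ has a non-trivial knot type $J$.
\item The arcs $\alpha$ and $\gamma$ have the same endpoints and the same linking number as the under-strand and over-strand of a crossing.
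\item An orientation-preserving homeomorphism of $M$ which fixes the four endpoints is isotopic to the identity on the four-punctured boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
The standard diagram for the hyperbolic knot $5_2$ is invariant under a half turn whose axis passes through the middle crossing of the twist and through the bigon of the clasp. Let $M$ be the quotient of the knot exterior by this strong inversion. Then (1) follows by lifting to the exterior.

The quotient of the knot together with the axis is a theta-curve. One constituent is the axis, and the other two are the knot types of the arcs of $M$. Let $\alpha$ be the short segment of the axis between the strands of the crossing. Its constituent has a diagram with two crossings, so is trivial. The group $\Z/2\times\Z/2$ acts on the double branched cover of $5_2$, and the quotients by its three involutions are the double branched covers of the constituents. Some involution acts trivially on the first homology $\Z/7$, so by transfer some constituent is knotted. This gives (2).

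For (3), choose the identification of the boundary to put the endpoints in place, and then correct the linking number by full twists on two adjacent ends. Finally, a homeomorphism as in (4) lifts to the knot exterior. Its action on the homology of the boundary torus has finite order by Mostow rigidity and preserves the longitude up to sign, so it is $\pm I$. A mapping class of the four-punctured sphere which fixes the punctures and lifts to $\pm I$ is trivial.
\end{proof}

\begin{definition}
To \emph{cage} a wall $W$ of width $b\ge 4$, add $W$ and a parallel copy just outside it to $D$ as two new components passing over $D$. Then replace each of the $2b$ new crossings by $M$, with $\gamma$ on the new component. We call the new components the \emph{circles}, and the copies of $M$ the \emph{vertex balls}.
\end{definition}

The vertex balls, the arcs of the circles, and the $b$ arcs of $L$ between the circles form the graph of a prism, which is $3$-connected. By Lemma \ref{lem:M}, deleting the circles gives back $L$. Each circle is a sum of $b$ copies of $J$, and has linking number zero with every other component. Caging adds $O(b)$ crossings.

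\begin{lemma}\label{lem:prime}
Caging all walls of a clean system gives a prime link. Moreover, the complement $Y$ of the vertex balls is clean for this link, and the boundaries of the vertex balls are incompressible.
\end{lemma}
\begin{proof}
Let $S\subset Y$ be a small sphere. It meets at most one component, so in each cage we can choose a circle which misses $S$. That circle lies on a parallel copy $\Sigma$ of the sphere of the wall. Removing the circle and the vertex balls from $\Sigma$ leaves two disks which miss the link. We show that $S$ bounds a trivial ball in $Y$, by induction on the number of curves in which it meets these disks.

No such curve is a meridian, so each one bounds an unpunctured disk in $S$. Surgering $S$ along an innermost subdisk of $\Sigma$ gives two small spheres, one of which misses the link. By induction both bound trivial balls in $Y$, and hence so does $S$.

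If there are no curves, then $S$ lies in a piece which is clean for $L$, and there it bounds a ball $X$ which is trivial for $L$. In each cage the vertex balls on $\Sigma$ lie outside $X$. A prism cannot be disconnected by cutting two edges, so $X$ contains no vertex ball. If $S$ misses the circles, we are done. Otherwise $X$ misses $L$ and contains one arc of a circle. This arc is unknotted, because the circle was unknotted before $M$ was inserted. Thus $Y$ is clean.

A compressing disk in $Y$ for the boundary of a vertex ball would separate two of its ends from the other two. But three of the ends are joined through the rest of the prism, so there is no such disk. By Lemma \ref{lem:M}(1), these spheres are incompressible.

We finish with the usual argument for sums of prime tangles \cite{L}. A small sphere which meets $\partial Y$ contains an innermost disk with at most one puncture. Together with a disk in $\partial Y$, it bounds a trivial ball, across which we can reduce the intersection. So the sphere can be moved into $Y$ or into a vertex ball, and then it bounds a trivial ball.
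\end{proof}

The next lemma says that a cage nearly remembers its wall.

\begin{lemma}\label{lem:rigid}
Fix a link with an ordered pair of components. At most $(8b)!$ equivalence classes of clean walls of width $b$ give this link when caged, with the given pair as inner and outer circles.
\end{lemma}
\begin{proof}
With cone angle $\pi$, a prime link is an irreducible orbifold. By Bonahon and Siebenmann \cite{BS}, it has a minimal family of incompressible tori and Conway spheres which cuts it into Seifert fibered and atoroidal pieces, and this family is unique up to isotopy. An incompressible Conway sphere which bounds a hyperbolic piece belongs to the family; see \cite[Chapter 3]{BMP}. So by Lemmas \ref{lem:M} and \ref{lem:prime} the vertex balls are pieces. They are exactly the pieces which are balls meeting one of the circles in a single arc of type $J$, since a circle does not have $b+1$ summands $J$.

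Hence a homeomorphism $h$ between two such caged links, respecting the circles, can be isotoped through maps of pairs to take vertex balls to vertex balls. It then gives a bijection between their $8b$ endpoints. It suffices to show that the walls are equivalent when this bijection agrees with the standard identification of the two cages.

In that case, Lemma \ref{lem:M}(4) lets us assume that $h$ is standard on the boundaries of the vertex balls. Put the crossings back in place of $M$, and redefine $h$ to be standard inside the balls. Now $h$ takes $L$ to $L'$ and one prism to the other. Near an edge $e$ of the prism, it differs from the standard map by some number $t_e$ of full twists. Consider a thin neighborhood of the prism in $S^2$. Its boundary curves have pairwise linking number zero. The two curves which run along $e$ share no other edge, so their images have linking number $\pm t_e$. Thus $t_e=0$, and we may assume that $h$ is standard near the prism.

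Away from the prism, the sphere of the wall consists of two disks in $Y$ which miss the link. Their images have the same boundaries as the corresponding disks for the second wall. The complement of the link in $Y$ is irreducible by Lemma \ref{lem:prime}, so they are isotopic relative to their boundaries. After this isotopy, $h$ is an equivalence of walls.
\end{proof}

\section{Counting Prime Links}\label{sec:count}
In this section we cut minimal diagrams along walls, using the following separator theorems.
\begin{theorem}[\cite{Mi,LT}]\label{thm:sep}
\leavevmode
\begin{enumerate}
\item Given a triangulation of $S^2$ with $\nu$ vertices, some of which are marked, there is a simple cycle of length $O(\sqrt\nu)$ with at most $2/3$ of the marked vertices strictly on each side.
\item For any $r\ge1$, one can delete $O(\nu/\sqrt r)$ vertices from a planar graph with $\nu$ vertices so that each remaining component has at most $r$ vertices.
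\end{enumerate}
\end{theorem}

Let $\mu=\limsup N_n^{1/n}$. By \cite{ST} we have $N_n\ge 6^n$ for large $n$, and by \cite{ST,S} we have $6.14<\mu<10.4$.

\begin{lemma}\label{lem:growth}
We have $e^{-O(n^{2/3})}\mu^n\le N_n\le n^{O(1)}\mu^n$.
\end{lemma}
\begin{proof}
Put $g(n)=n\log\mu-\log N_n$, so that $\liminf g(n)/n=0$.

By Lemma \ref{lem:active}, a small circle around a non-idle crossing is a clean wall of width $4$. If we number it starting from the over-strand, then the tangle outside it determines the link. Given links in $\A_n$ and $\A_{n'}$, glue these two tangles along their walls and cage the result. By Lemmas \ref{lem:prime} and \ref{lem:rigid}, there is a constant $C$ with
$N_nN_{n'}\le 32!\,(n+n'+C)^2N_{n+n'+C}$. That is,
\begin{equation}\label{eq:super}
g(n+n'+C)\le g(n)+g(n')+O(\log(n+n')).
\end{equation}
Setting $n_0=n$ and $n_{i+1}=2n_i+C$, we get $g(n_i)/2^i\le g(n)+O(\log n)$ uniformly in $i$. Letting $i\to\infty$ gives $g(n)\ge -O(\log n)$, which is the upper bound.

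For the lower bound, first set aside the links which are summands of a link having a prime diagram with at most $0.67n$ crossings. (Compare \cite[Proposition 2]{Mal}.) There are $O(13.5^k)$ prime diagrams with $k$ crossings \cite{W}, and each has at most $k$ summands. So for large $n$ we have set aside at most $5.8^n\le N_n/2$ links.

Let $L\in\A_n$ be any other link. Make its diagram a subcomplex of a triangulation with $O(n)$ vertices, and mark the crossings. Perturbing the cycle from Theorem \ref{thm:sep}(1) gives a wall of width $b=O(\sqrt n)$ with at most $0.67n$ crossings on each side. We claim that both of its tangles are clean. If not, then since $L$ is prime, one of them contains a one-string tangle whose closure is $L$. Close up that side with arcs having no crossings, and split the result into prime diagrams. Uniqueness of prime decomposition \cite{H} shows that $L$ was set aside. This proves the claim, and it follows that $b\ge4$.

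Now close up each tangle with arcs having no crossings, and cage the wall. Lemmas \ref{lem:prime} and \ref{lem:rigid} show that at most $(8b)!\,n^2N_{k+O(b)}$ tangles with $k$ crossings and $b$ ends can occur. The two tangles determine $L$. Hence for large $n$ there are $n_1,n_2\in[n/4,3n/4]$ with $n\le n_1+n_2\le n+O(\sqrt n)$ and
\begin{equation}\label{eq:sub}
g(n)\ge g(n_1)+g(n_2)-O(\sqrt n\log n).
\end{equation}

Suppose that $r$ is large and $g(s)>s^{2/3}$ for all $s\in[r,4r]$. Then for some $\delta>0$ we have $g(s)\ge\delta s+\frac12s^{2/3}$ on this interval. Since $n_1^{2/3}+n_2^{2/3}\ge1.2\,n^{2/3}$, induction using \eqref{eq:sub} extends this inequality to all $s\ge r$. That contradicts $\liminf g(n)/n=0$. So for each large $n$ there is $s\in[n/8,n/2]$ with $g(s)\le s^{2/3}$. Then \eqref{eq:super} gives $g(n)\le g(n-s-C)+n^{2/3}$, and by induction $g(n)=O(n^{2/3})$.
\end{proof}

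We will also need many different places at which to modify a link. The idea is that a link with few such places has a short description, in which repeated tangles are replaced by pointers, as in Lempel--Ziv compression.

\begin{lemma}\label{lem:walls}
For all but $e^{o(n)}$ links in $\A_n$, the chosen diagram has a system of at least $n/(\log n)^2$ pairwise inequivalent active walls, each of width at most $(\log n)^{0.9}$.
\end{lemma}
\begin{proof}
Put $t=\lceil(\log n)^{1.2}\rceil$ and $b=\lfloor(\log n)^{0.9}\rfloor$. Let $D$ be the diagram of a link $L\in\A_n$ for which the conclusion fails. We may assume that $D$ has at least $t$ crossings.

First, we divide $D$ into parts. By Theorem \ref{thm:sep}(2), the crossings can be divided into connected blocks of size at most $t^{2/3}$, with $O(nt^{-1/3})$ edges between blocks. Take a spanning tree of $D$ which contains a spanning tree of each block. It has degree at most $4$, so deleting at most $n/t$ edges cuts it into subtrees with between $t$ and $4t$ vertices. Call their vertex sets \emph{parts}. At most $n/t$ blocks have been split, so there are still only $O(nt^{-1/3})$ edges between different parts.

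Fix a point $\infty$ off $D$. For a part $P$, take a thin neighborhood of the subgraph which it spans, and fill in the complementary regions not containing $\infty$. This gives a disk $\Delta_P$. These disks are disjoint or nested, and $\partial\Delta_P$ meets only edges which leave $P$. List the parts so that each $P$ is followed immediately by the other parts in $\Delta_P$.

Second, we go through the list, skipping any part which lies in the disk of an earlier copied part. We put each remaining part $P$ in the first of the following classes which applies.
\begin{itemize}
\item $P$ is \emph{idle} if all of its crossings are idle.
\item $P$ is \emph{exceptional} if $\partial\Delta_P$ is not an active wall of width at most $b$.
\item $P$ is \emph{copied} if $\partial\Delta_P$ is equivalent to $\partial\Delta_Q$ for an earlier fresh part $Q$.
\item Otherwise $P$ is \emph{fresh}.
\end{itemize}
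By assumption there are fewer than $n/(\log n)^2$ fresh parts. At most one non-idle part has only idle crossings outside its disk, so there are $O(nt^{-1/3}/b)$ exceptional parts. Hence the fresh and exceptional parts contain $o(n)$ crossings in total. If $P$ is copied from $Q$, then $\Delta_P\not\subset\Delta_Q$. Otherwise, replacing the contents of $\Delta_Q$ by those of $\Delta_P$ would give a smaller diagram for $L$. So every part in $\Delta_Q$ comes before $P$.

Third, we form the \emph{sketch} of $D$ by contracting each idle part, and the disk of each copied part, to a vertex. We keep the remaining crossings and the walls of the fresh parts. At an idle vertex we record how $L$ pairs up the incident ends. At a copied vertex we record $Q$ and the first end. The sketch is a connected plane graph with $o(n)$ edges. Its fresh walls, pairings, and pointers can be chosen in at most
\[
n^{O(bn/(\log n)^2)}\cdot t^{O(nt^{-1/3})}\cdot n^{O(n/t)}=e^{o(n)}
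\]
ways. So there are $e^{o(n)}$ sketches.

Finally, we show that the sketch determines $L$ up to mirror image. Go through the copied parts $P$ in order, each time replacing the contents of $\Delta_P$ by the current contents of $\Delta_Q$. At each stage, the link is identified with $L$ by a homeomorphism supported in the balls replaced so far. On the ball of $P$, this is the previous identification on the ball of $Q$, followed by the equivalence of walls. Since the equivalence is a homeomorphism of the whole pair $(S^3,L)$, copies of idle crossings are idle.

We end with a diagram for $L$ made of copies of fresh, exceptional, and idle parts. The sketch determines this diagram except inside the idle parts, where it gives the pairing of the ends. So we can choose an orientation and write down a presentation for the fundamental quandle, using the Wirtinger relations at the known crossings and setting all generators at each idle part equal. This determines $L$ up to mirror image.
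\end{proof}

\section{Clusters of Rings}\label{sec:clusters}
In this section we define the patterns to be exchanged. They contain many parallel components, which make an inefficient drawing expensive. This device is familiar from crossing numbers of graphs \cite{GJ}.

A two-bridge link with two components and crossing number $k$ is the closure of a rational tangle with $k$ crossings. Closing this tangle around a solid torus gives a pattern made of two unknots, each of winding number one. By the symmetry of rational tangles, the pattern is invariant under the half turn which reverses the core. We fix one such pattern for each of these links.

Fix a large integer $m$ and put $q=2^{\lfloor m/2\rfloor}$. The number of two-component two-bridge links with crossing number $m$ is at least a constant times $2^m$ \cite{ES}. Choose $q$ of them, and call them \emph{labels}. Let $S_0$ be the $(2,4)$ torus link and let $S_1$ be the Whitehead link. Both are chiral, and $S_s$ has crossing number $4+s$.

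\begin{definition}
Take $m+2$ disjoint tubes in $D^2\times S^1$, each the product of a subdisk with $S^1$. A \emph{positive cluster pattern} in \emph{state} $s\in\{0,1\}$ consists of the cores of $m$ tubes, called \emph{rings}, a label in one more tube, and $S_s$, called the \emph{switch}, in the last tube. Its mirror image is a \emph{negative cluster pattern} in state $s$. The sign and the label together make up the \emph{color}.
\end{definition}

We always insert patterns along unknotted components using the zero framing. By the symmetry above, the result does not depend on an orientation of the component. So a homeomorphism of links induces a homeomorphism of their satellites whenever corresponding components carry the same pattern.

\begin{definition}
A \emph{cluster} in a prime link $L$ is a sublink $\sigma$ such that
\begin{enumerate}
\item there is an unknotted solid torus $V$ with $V\cap L=\sigma$, in which $\sigma$ is a cluster pattern,
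\item the core of $V$ has linking number $\pm1$ with two components of $L-\sigma$, the \emph{anchors}, and linking number zero with the others, and
\item no component outside $\sigma$ links both anchors.
\end{enumerate}
Here two components \emph{link} if their linking number is non-zero.
\end{definition}

As a link in $S^3$, a cluster is the split union of its rings, label, and switch, so its color and state are well defined. Its rings can be permuted by homeomorphisms supported in $V$. The \emph{core} of $L$ is the sublink obtained by keeping just one ring from each cluster, marked with the color of that cluster. To \emph{strip} a cluster is to delete all of it except for two rings.

\begin{lemma}\label{lem:add}
Adding to a prime link $L$ an unknotted component $K$ which links two components of $L$ gives a prime link.
\end{lemma}
\begin{proof}
A small sphere which misses $K$ bounds a ball which is trivial for $L$. A knot in this ball links at most one component of $L$, so $K$ is outside it. A small sphere which meets $K$ bounds a ball which misses $L$, and the arc of $K$ in this ball is unknotted.
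\end{proof}

\begin{lemma}\label{lem:structure}
Let $L$ be a prime link.
\begin{enumerate}
\item Distinct clusters are disjoint, and no anchor lies in a cluster.
\item $L$ is obtained from its core by inserting the cluster patterns along the marked rings.
\item Stripping any set of clusters gives a prime link.
\item Changing the states in (2) gives a prime link whose clusters are exactly the inserted patterns. In particular, it has the same core.
\end{enumerate}
\end{lemma}
\begin{proof}
A component of a cluster links at most three components, while an anchor links at least $m\ge4$. So any component of a cluster determines the anchors, and these determine the cluster. This proves (1). The solid torus $V$ is a tubular neighborhood of any one of its rings, and deleting the rest of $\sigma$ does not affect the other solid tori. So (2) follows by induction.

For (3), a small sphere for the stripped link misses one ring from each remaining pair. We recover $L$ by inserting patterns with $m-1$ rings in thin neighborhoods of those rings. The sphere bounds a ball which is trivial for $L$. This ball contains none of the neighborhoods, so it is also trivial for the stripped link.

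For (4), it is enough to change one state. The new link is prime by (3) and Lemma \ref{lem:add}. We can put the new switch very close to a ring of its cluster, so all of the other clusters remain clusters. The change is reversible, so no additional cluster appears.
\end{proof}

\begin{definition}
A cluster is \emph{visible} if one of its rings is involved in exactly four crossings of the chosen diagram. It is \emph{rigid} if its marked ring is preserved by every self-homeomorphism of the core which respects the markings and colors.
\end{definition}

Rigidity depends only on the core, so it is unaffected by changes of state. Moreover, changing the states of two different sets of rigid clusters gives two different links. Indeed, a homeomorphism between the links would take clusters to clusters and induce a self-homeomorphism of the core, so it would match each rigid cluster with itself.

Put $w=5m+12$.

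\begin{lemma}\label{lem:cost}
Let $L\in\A_n$.
\begin{enumerate}
\item Stripping $i$ clusters gives a link with crossing number at most $n-iw$. If none of them is visible, the crossing number is at most $n-iw-i(m-2)/2$.
\item Changing $i$ visible clusters from state $0$ to state $1$, and $i'$ visible clusters from state $1$ to state $0$, gives a link in $\A_{n+i-i'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Stripping a cluster deletes $m+2$ components, each of which crosses each anchor at least twice. The label has at least $m$ crossings of its own, and the switch has at least $4$. This accounts for $4(m+2)+m+4=w$ crossings, and by Lemma \ref{lem:structure}(1) none is counted for two clusters. If the cluster is not visible, then each of the $m-2$ deleted rings is involved in a further crossing, which it shares with at most one other ring. This proves (1).

For (2), deleting a switch in state $s$ removes at least $8+(4+s)$ crossings. A ring with four crossings projects to a simple closed curve which crosses only the anchors. Drawing the switch in state $s'$ alongside this curve adds exactly $8+(4+s')$ crossings, none of which involves a ring. So the changes can be made one after another.
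\end{proof}

To show that most clusters are rigid, we will use the following consequence of Burnside's lemma.

\begin{lemma}\label{lem:burnside}
Let $G$ be a group of permutations of $i$ points, acting on their colorings by $Q$ colors. The colorings whose stabilizer fixes no point form at most $3Q^{7i/8}$ orbits.
\end{lemma}
\begin{proof}
Such a stabilizer $H$ has at most $i/2$ orbits on the points, so its elements fix at most $i/2$ points on average. Hence at least a third of them fix at most $3i/4$ points. A permutation with this property has at most $7i/8$ cycles, so it fixes at most $Q^{7i/8}$ colorings. The number of orbits is the sum of $|H|/|G|$ over the colorings in question, which is therefore at most $3Q^{7i/8}$.
\end{proof}

\section{The Ratio Limit}\label{sec:main}
We now let the size of the clusters grow with $n$. Put
\[
m=\left\lceil\frac{\log n}{200}\right\rceil,\qquad x=nq\mu^{-w},\qquad \theta=q^{-1/20},\qquad j=\lceil\theta^2x\rceil,
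\]
with $q$ and $w$ as in Section \ref{sec:clusters}. Then $\theta$ is comparable to $n^{-c}$, where $c=(\log2)/8000$. Since $6<\mu<10.4$, for large $n$ we have $x\le n$ and $\theta^3x\ge n^{0.93}$.

Call a subset of $\A_n$ \emph{negligible} if its size is $O(e^{-n^{0.9}}N_n)$. By Lemma \ref{lem:growth}, any set of size at most $n^{O(1)}\mu^ne^{-n^{0.91}}$ is negligible.

\begin{lemma}\label{lem:many}
Outside a negligible set, each link in $\A_n$ has at least $\theta x$ clusters of each sign.
\end{lemma}
\begin{proof}
By taking mirror images, it is enough to consider positive clusters. Put $i=\lceil\theta x\rceil$ and $b=\lfloor(\log n)^{0.9}\rfloor$. Let $\F$ be the set of links which have fewer than $i$ positive clusters and satisfy the conclusion of Lemma \ref{lem:walls}. For each $L\in\F$, fix a system of walls as in that lemma.

Choose $i$ of these walls and a label for each. This can be done in at least $(nq/(i\log^2n))^i$ ways. Cage the chosen walls. In each cage, draw a small ring with four crossings around the two circles, and insert along it the positive cluster pattern in state $0$ with the chosen label. The result $L'$ is prime by Lemmas \ref{lem:active}, \ref{lem:prime} and \ref{lem:add}, and it has at most $n+i(w+O(b))$ crossings.

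The only components which link a circle are those of the pattern inserted at its cage. So the inserted patterns are clusters, anchored at the circles. Any other cluster of $L'$ lies in the sublink $L$ along with its anchors, and is a cluster of $L$. Thus $L'$ has at most $2i$ positive clusters.

Given $L'$, there are at most $4^i$ choices for the set of inserted clusters, and $2^i$ ways to order their anchors. These choices determine $L$ and the labels. Deleting the inserted clusters and all but one pair of circles gives $L$ with a single wall caged. By Lemma \ref{lem:rigid}, there are at most $b\,(8b)!=n^{o(1)}$ possibilities for the class of that wall, and the class determines the wall within our system. So each $L'$ arises at most $n^{o(i)}$ times. By Lemma \ref{lem:growth},
\[
|\F|\left(\frac{nq}{i\log^2n}\right)^i\le n^{o(i)}\mu^{n+iw}.
\]
Hence $|\F|\le\mu^n(n^{o(1)}\theta)^i$, and $\F$ is negligible.
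\end{proof}

\begin{lemma}\label{lem:few}
Outside a negligible set, each link in $\A_n$ has fewer than $j$ clusters which are not visible, and fewer than $j$ which are not rigid.
\end{lemma}
\begin{proof}
Suppose first that $L$ has $j$ clusters which are not visible, and strip them. We can recover $L$ from the stripped link, a set $R$ containing one ring from each remaining pair, and a color and a state for each member of $R$. By Lemmas \ref{lem:growth}, \ref{lem:structure} and \ref{lem:cost}, the number of such $L$ is at most
\[
n^{O(1)}\mu^{n-jw-j(m-2)/2}\left(\frac{en}{j}\right)^j(4q)^j
\le n^{O(1)}\mu^n\left(4e\,\theta^{-2}\mu^{-(m-2)/2}\right)^j.
\]
The last expression in parentheses tends to zero, so these links are negligible.

Now suppose that $L$ has exactly $i\ge j$ clusters which are not rigid. Strip all of these to get a link $\Lambda\in\A_{n-iw}$, and choose $R$ as before. Let $G$ be the group of permutations of $R$ induced by self-homeomorphisms of $\Lambda$ which preserve $R$. A self-homeomorphism of the core of $L$ which respects markings and colors preserves each rigid ring. So it induces a self-homeomorphism of $\Lambda$ which preserves $R$ and its coloring. Hence the stabilizer of this coloring in $G$ fixes no member of $R$.

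Colorings in the same orbit give the same set of at most $2^i$ links as the states vary. So by Lemma \ref{lem:burnside}, the number of such $L$ is at most
\[
n^{O(1)}\mu^{n-iw}\left(\frac{en}{i}\right)^i\cdot3(2q)^{7i/8}\cdot2^i
\le n^{O(1)}\mu^n\left(4e\,\theta^{-2}q^{-1/8}\right)^i.
\]
Since $\theta^{-2}q^{-1/8}=q^{-1/40}$ tends to zero, the sum over $i\ge j$ is negligible.
\end{proof}

Let $\F_n\subset\A_n$ be the set of links satisfying the conclusions of Lemmas \ref{lem:many} and \ref{lem:few}. Fix a sign, and let $u=u(L)$ and $v=v(L)$ be the numbers of rigid clusters of that sign in states $0$ and $1$. These are invariants of $L$, and do not refer to a diagram. On $\F_n$ we have $u+v\ge\theta x-j$, so that $j\le3\theta(u+v)$ for large $n$. Below, a binomial coefficient with negative upper entry is zero.

\begin{lemma}\label{lem:exchange}
For every $i\ge1$,
\[
\sum_{L\in\F_n}\binom{u-j}{i}\Big/\binom{v+i}{i}\le N_{n+i}
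\qquad\text{and}\qquad
\sum_{L\in\F_n}\binom{v-j}{i}\Big/\binom{u+i}{i}\le N_{n-i}.
\]
\end{lemma}
\begin{proof}
Change $i$ visible rigid clusters of the given sign from state $0$ to state $1$. By Lemma \ref{lem:cost}(2), this produces at least $\binom{u-j}{i}$ different links $L'\in\A_{n+i}$ from $L$. Each has $v(L')=v+i$. We get back to $L$ by changing $i$ of these $v(L')$ clusters, so $L'$ comes from at most $\binom{v(L')}{i}$ links. This proves the first inequality. The second follows by interchanging the states.
\end{proof}

\begin{lemma}\label{lem:balance}
There is a constant $A$ such that $(\mu-A\theta)v<u<(\mu+A\theta)v$ outside a negligible set.
\end{lemma}
\begin{proof}
Let $L\in\F_n$ have $u\ge(\mu+A\theta)v$. Then $j\le6\theta u$, so if $A$ is large enough,
\[
\binom{u-j}{j}\Big/\binom{v+j}{j}\ge\left(\frac{u-2j}{v+j}\right)^j\ge\mu^j(1+\theta)^j.
\]
By Lemma \ref{lem:exchange} with $i=j$ and Lemma \ref{lem:growth}, there are at most $n^{O(1)}\mu^n(1+\theta)^{-j}$ such links. This is negligible because $\theta j\ge n^{0.93}$. Similarly, if $u\le(\mu-A\theta)v$ then $j\le36\theta v$, and $(v-2j)/(u+j)\ge(1+\theta)/\mu$ for large $A$. The second inequality of Lemma \ref{lem:exchange} then gives the same bound.
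\end{proof}

Thus exchanging many clusters at once determines the ratio $u/v$. Exchanging a single cluster now proves the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:balance}, outside a negligible set we have
\[
\frac{u-j}{v+1}=\mu+O(\theta)\qquad\text{and}\qquad\frac{v-j}{u+1}=\frac1\mu+O(\theta).
\]
Lemma \ref{lem:exchange} with $i=1$ gives $N_{n+1}\ge(\mu-O(\theta))N_n$ and $N_{n-1}\ge(\mu^{-1}-O(\theta))N_n$. These hold for all large $n$, so
\begin{equation}\label{eq:ratio}
N_{n+1}/N_n=\mu+O(n^{-c}).
\end{equation}
Then $P_n=N_n-N_{n-1}=(1-\mu^{-1}+O(n^{-c}))N_n$, and the formula for $P_{n+1}/P_n$ follows.

It remains to check that \eqref{eq:ratio} holds for the other conventions. Knots have no clusters, so they are negligible by Lemma \ref{lem:many}. For mirror images, write $u^\pm$ and $v^\pm$ for the values of $u$ and $v$ for the two signs. Let $a_d$ be the number of links in $\A_n$ with $v^+-v^-=d$. Every amphichiral link has $d=0$.

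Change one visible rigid positive cluster from state $0$ to state $1$, and one visible rigid negative cluster from state $1$ to state $0$. This gives a link in $\A_n$ and increases $d$ by $2$. Outside a negligible set, each link has at least $(u^+-j)(v^--j)$ different images, each of which comes from at most $(v^++1)(u^-+1)$ links. The ratio of these numbers is $1+O(\theta)$, so uniformly in $d$,
\[
a_{d+2}\ge(1-O(\theta))\,a_d-O(e^{-n^{0.9}}N_n).
\]
Summing $a_{2i}$ over $0\le i<1/\theta$ shows that $a_0=O(\theta N_n)$. Hence identifying mirror images replaces $N_n$ by $(\frac12+O(\theta))N_n$, which preserves \eqref{eq:ratio}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
This follows from Theorem \ref{thm:main}, since $\mu>6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
For large $n$ we have $P_n\ge N_n/2$, so it is enough to bound the proportions in $\A_n$. Knots and amphichiral links were treated above. Two rings of a cluster cobound an essential annulus in the link exterior. So a hyperbolic link has no clusters, and Lemma \ref{lem:many} applies.
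\end{proof}

\section{Examples}\label{sec:examples}
The count in Lemma \ref{lem:cost} is sharp, as can be seen in the simplest link with a cluster.

\begin{example}
Draw a ring with four crossings around one strand from each component of the Hopf link, and insert a cluster pattern in state $s$. The result is prime by Lemma \ref{lem:add}, and the diagram has $5m+22+s$ crossings. In any other diagram, the anchors cross each other at least twice and cross the cluster at least $4(m+4)$ times, while the label and switch need at least $m$ and $4+s$ crossings. So the diagram is minimal, and changing the state changes the crossing number by exactly one.
\end{example}

Theorem \ref{thm:main} also describes the shape of a large link table.

\begin{example}
Choose a link uniformly at random from a table of all prime links with at most $n$ crossings. By \eqref{eq:ratio}, for each fixed $k\ge0$ the probability that its crossing number is $n-k$ tends to $(1-\mu^{-1})\mu^{-k}$. In particular, for all large $n$, between $83\%$ and $91\%$ of the table consists of links with exactly $n$ crossings.
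\end{example}

\begin{thebibliography}{BMP03}

\bibitem[Ada94]{A} C.~Adams, \emph{The Knot Book}, W.~H.~Freeman, New York, 1994.

\bibitem[BMP03]{BMP} M.~Boileau, S.~Maillot and J.~Porti, \emph{Three-dimensional orbifolds and their geometric structures}, Panoramas et Synth\`eses 15, Soc. Math. France, 2003.

\bibitem[BS87]{BS} F.~Bonahon and L.~Siebenmann, The characteristic toric splitting of irreducible compact 3-orbifolds, \emph{Math. Ann.} 278 (1987), 441--479.

\bibitem[ES87]{ES} C.~Ernst and D.~W.~Sumners, The growth of the number of prime knots, \emph{Math. Proc. Cambridge Philos. Soc.} 102 (1987), 303--315.

\bibitem[FR92]{FR} R.~Fenn and C.~Rourke, Racks and links in codimension two, \emph{J. Knot Theory Ramifications} 1 (1992), 343--406.

\bibitem[GJ83]{GJ} M.~R.~Garey and D.~S.~Johnson, Crossing number is NP-complete, \emph{SIAM J. Algebraic Discrete Methods} 4 (1983), 312--316.

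\bibitem[Has58]{H} Y.~Hashizume, On the uniqueness of the decomposition of a link, \emph{Osaka Math. J.} 10 (1958), 283--300.

\bibitem[Joy82]{J} D.~Joyce, A classifying invariant of knots, the knot quandle, \emph{J. Pure Appl. Algebra} 23 (1982), 37--65.

\bibitem[Kes63]{K} H.~Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem[KS01]{KS} S.~Kunz-Jacques and G.~Schaeffer, The asymptotic number of prime alternating links, in \emph{Formal Power Series and Algebraic Combinatorics}, 2001.

\bibitem[Lic81]{L} W.~B.~R.~Lickorish, Prime knots and tangles, \emph{Trans. Amer. Math. Soc.} 267 (1981), 321--332.

\bibitem[LT80]{LT} R.~J.~Lipton and R.~E.~Tarjan, Applications of a planar separator theorem, \emph{SIAM J. Comput.} 9 (1980), 615--627.

\bibitem[Mad99]{Mad} N.~Madras, A pattern theorem for lattice clusters, \emph{Ann. Comb.} 3 (1999), 357--384.

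\bibitem[Mal19]{Mal} A.~V.~Malyutin, Hyperbolic links are not generic, arXiv:1907.04458.

\bibitem[Mat82]{Mat} S.~V.~Matveev, Distributive groupoids in knot theory, \emph{Mat. Sb.} 119(161) (1982), 78--88.

\bibitem[MT93]{MT} W.~Menasco and M.~Thistlethwaite, The classification of alternating links, \emph{Ann. of Math.} 138 (1993), 113--171.

\bibitem[Mil86]{Mi} G.~L.~Miller, Finding small simple cycle separators for 2-connected planar graphs, \emph{J. Comput. System Sci.} 32 (1986), 265--279.

\bibitem[Sto04]{S} A.~Stoimenow, On the number of links and link polynomials, \emph{Q. J. Math.} 55 (2004), 87--98.

\bibitem[ST98]{ST} C.~Sundberg and M.~Thistlethwaite, The rate of growth of the number of prime alternating links and tangles, \emph{Pacific J. Math.} 182 (1998), 329--358.

\bibitem[Wel92]{W} D.~J.~A.~Welsh, On the number of knots and links, in \emph{Sets, Graphs and Numbers (Budapest, 1991)}, Colloq. Math. Soc. J\'anos Bolyai 60, North-Holland, 1992, 713--718.

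\end{thebibliography}
\end{document}
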